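\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\V}{\mathbb V}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tp}{\langle p^\infty\rangle}
\newcommand{\ov}{\overline}

\title{Generic vanishing for rigid analytic varieties}
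\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper rigid analytic variety over a finite extension of $\Q_p$, with a morphism to an abeloid variety $A$. We prove that the generic vanishing theorems of Green and Lazarsfeld hold for $X$, with no assumption of algebraicity or of K\"ahler type. The jump loci of the groups $H^b(X,\Omega^a_X\otimes L)$, for $L\in A^\vee$, are finite unions of translates of abeloid subvarieties, and they satisfy the same codimension bounds as for projective varieties. The translates need not be torsion. As an application, we show that the Albanese map of a smooth proper rigid analytic variety of Kodaira dimension zero is surjective. Along the way, we prove generic vanishing for perverse sheaves on abeloid varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

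Let $K$ be a finite extension of $\Q_p$ and $C=\mathbb C_p$. An abeloid variety is a smooth proper connected rigid analytic group. These groups are the $p$-adic counterparts of compact complex tori, and most of them are not algebraic. In this paper, we study how the coherent cohomology of a smooth proper rigid analytic variety varies under twists by line bundles coming from an abeloid variety.

\subsection{Background and motivation}
Let $X$ be a compact K\"ahler manifold. Green and Lazarsfeld proved that $H^i(X,L)=0$ for general $L\in\Pic^0(X)$ when $i$ is less than the dimension of the Albanese image \cite{GL87}. They also proved that the loci where the cohomology jumps are finite unions of translates of subtori \cite{GL91}. For projective $X$, Simpson showed that the translates are torsion \cite{Sim93}, and Popa--Schnell found sharp bounds for all the sheaves $\Omega^a_X$ \cite{PS13}. Ein--Lazarsfeld \cite{EL97} used this theory to recover Kawamata's theorem \cite{Kaw81} that the Albanese map is surjective in Kodaira dimension zero.

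Over the complex numbers the K\"ahler hypothesis cannot be dropped. Let $\Sigma\to\mathbb P^1$ be a hyperelliptic curve of genus $3$, and let $N$ be the pullback of $\cO(1)$. Pull back to $\Sigma$ the twistor family of a flat real $4$-torus. This gives a threefold $f:X\to\Sigma$ with $\omega_X$ trivial and $R^1f_*\cO_X=N^{\oplus2}$; the construction goes back to Calabi, see \cite{Fei16}. The image of $X$ in the Jacobian of $\Sigma$ is a curve, and $h^1(X,f^*L)$ jumps along a theta divisor.

The $p$-adic situation is different. By Scholze \cite{Sch13}, the Hodge--Tate decomposition holds for every smooth proper rigid analytic variety over $K$. This raises the problem of deciding which theorems of K\"ahler geometry hold for such varieties, and under what hypothesis; see \cite[\S2]{Sch18} and \cite{HL20}. Hansen--Li proposed projective reduction as a substitute for the K\"ahler condition, but Petrov \cite{Pet21} showed that Hodge symmetry fails even in the case of good projective reduction.

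We settle this problem for the theorems of Green and Lazarsfeld: no hypothesis is needed. To our knowledge, they were previously available in the rigid analytic setting only through the algebraic case. The existing proofs use Hodge symmetry \cite{GL87,GL91}, ample line bundles on $A$ \cite{Hac04}, or polarizable Hodge modules \cite{PS13,PPS17}, and none of these is at our disposal.

\subsection{Cohomology jump loci}
Let $X$ be a smooth proper geometrically connected rigid analytic variety of dimension $n$ over $K$. Let $f:X\to A$ be a morphism to an abeloid variety over $K$, with dual $A^\vee$. For $L\in A^\vee(C)$ put
\[
h^{a,b}(L)=\dim H^b(X_C,\Omega^a_{X_C}\otimes f^*L),\qquad
V^{a,b}_r=\{L: h^{a,b}(L)\ge r\}.
\]
The sets $V^{a,b}_r$ are closed analytic subsets of $A^\vee_C$, defined over $K$. Write $V^{a,b}=V^{a,b}_1$. Let $A_l\subset f(X)$ be the locus where the fiber of $f$ has dimension at least $l$. The \emph{defect of semismallness} of $f$ is
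\[
\delta(f)=\max\{2l+\dim A_l-n: A_l\neq\emptyset\}.
\]

\begin{theorem}[Theorems \ref{thm:codim} and \ref{thm:linear}]\label{thm:A}
Let $d=\dim f(X)$.
\begin{enumerate}
\item Every irreducible component of $V^{a,b}_r$ is a translate of an abeloid subvariety of $A^\vee_C$.
\item We have $\codim V^{n,i}\ge i-(n-d)$. Equivalently, $\codim V^{0,i}\ge d-i$.
\item We have $\codim V^{a,b}\ge|a+b-n|-\delta(f)$.
\end{enumerate}
\end{theorem}

In particular $H^i(X_C,f^*L)=0$ for $i<d$ and general $L$, and $\chi(X,\omega_X)\ge0$ if $d=n$. Simpson's theorem, on the other hand, does not carry over: the translates in (1) need not be torsion, see Example \ref{ex:torsion}.

\subsection{Constructible sheaves on abeloid varieties}
The topological input for Theorem \ref{thm:A} concerns Zariski-constructible sheaves in the sense of Bhatt--Hansen \cite{BH22}. Let $\Ch(A)$ be the group of continuous characters $T_pA\to\ov\Q_p^\times$. A \emph{linear subset of corank $b$} is the set of characters with a prescribed restriction to $T_pB$, for some abeloid subvariety $B$ of dimension $b$.

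\begin{theorem}[Theorems \ref{thm:sheaf} and \ref{thm:complex}]\label{thm:B}
Let $A$ be an abeloid variety over $C$, and $\cG$ a bounded Zariski-constructible complex of $p$-adic sheaves on $A$.
\begin{enumerate}
\item Each set $\{\chi\in\Ch(A):\dim H^k(A,\cG\otimes\chi)\ge r\}$ is a finite union of linear subsets.
\item If $\cG$ is perverse and $r\ge1$, these linear subsets have corank at least $|k|$.
\end{enumerate}
\end{theorem}

For complex abelian varieties this is due to Schnell \cite{Schn15}, whose theorem we use; see also Kr\"amer--Weissauer \cite{KW15}. Bhatt--Schnell--Scholze \cite{BSS18} treat perverse sheaves on compact complex tori, using that the universal cover is Stein. For $\ell$-adic sheaves on abelian varieties in positive characteristic, see \cite{EK21,RS26}. Our reduction to abelian varieties is in the spirit of the structure theorem of Pareschi--Popa--Schnell \cite{PPS17} for Hodge modules on complex tori, but it needs no polarization and no semisimplicity.

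We explain how Theorem \ref{thm:A} follows. Consider Fargues' $p$-divisible rigid analytic group $A^\vee\tp\subset A^\vee$ \cite{Far19}. By Heuer \cite{Heu24}, its points define characters of $T_pA$. By the Fontaine decomposition of an abeloid variety \cite{NSZ26}, it contains every $C$-point of $A^\vee$ up to prime-to-$p$ torsion. The groups $H^b(X,\Omega^a_X\otimes L)$ are then the Hodge--Tate pieces of the cohomology of a character, and (1) and (3) follow from Theorem \ref{thm:B}. Part (2) is finer, because it does not see the special fibers of $f$. The piece of weight $n$ cannot come from a subvariety of smaller dimension. It therefore survives when the fibers of excess dimension are removed, and this replaces the use of Hodge symmetry.

\subsection{Varieties of Kodaira dimension zero}
Write $P_m(X)=h^0(X,\omega_X^m)$. Recall that $X$ has Kodaira dimension zero if $\max_{m\ge1}P_m(X)=1$.

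\begin{theorem}[Theorem \ref{thm:kawamata}]\label{thm:C}
Assume that $X$ has Kodaira dimension zero, or that $P_1(X)=P_2(X)=1$. Then $f(X_C)$ is a translate of an abeloid subvariety of $A_C$. In particular, the Albanese map of $X$ in the sense of \cite{HL20} is surjective.
\end{theorem}

This is the rigid analytic form of the surjectivity statement in Ueno's Conjecture K \cite{Uen75}. We do not prove that the fibers are connected. Calabi's threefold shows that Theorem \ref{thm:A}(1) and Theorem \ref{thm:C} are both false for compact complex manifolds.

\subsection{Organization of paper}
In section \ref{sec:geom}, we study subvarieties of abeloid varieties. In section \ref{sec:sheaves}, we prove Theorem \ref{thm:B}. In section \ref{sec:HT}, we relate line bundles to characters. Theorem \ref{thm:A} is proved in section \ref{sec:GV}, and Theorem \ref{thm:C} in section \ref{sec:kod}.

\subsection{Notation and conventions}
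\begin{itemize}
\item We put $\Gamma_K=\mathrm{Gal}(\ov K/K)$. Points of rigid spaces are classical points, and closed means Zariski closed. A subvariety is a reduced irreducible closed subspace.
\item The empty set has infinite codimension, and finite unions may be empty.
\item We often write $L$ for the pullback of a line bundle $L$ on $A$ to a space over $A$.
\item We use rigid GAGA, Kiehl's finiteness theorem and resolution of singularities \cite{Tem12} freely.
\end{itemize}

\section{Subvarieties of abeloid varieties}\label{sec:geom}
In this section, we show that a subvariety of an abeloid variety either lies in a translate of an abelian variety, or is invariant under a nonzero abeloid subvariety together with any finite set of its divisors.

\subsection{Basic facts}
We recall some standard consequences of uniformization and duality; see \cite[Chapters 6 and 7]{Lut16} and \cite[\S2]{NSZ26}. Let $A$ be an abeloid variety of dimension $g$. A connected closed subgroup $B\subset A$ is an abeloid variety. The quotient $A/B$ is an abeloid variety, the map $A\to A/B$ is smooth and proper, and $A^\vee\to B^\vee$ is surjective. We have $A[N](C)\cong(\Z/N)^{2g}$ and $T_p(A/B)=T_pA/T_pB$. Connected finite \'etale covers of $A_C$ are isogenies, so $\pi_1(A_C,0)=\varprojlim_NA[N](C)$; see \cite[\S4]{HL20}.

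By GAGA, a homomorphic image of an abelian variety is algebraic. Hence a finite sum of abelian subvarieties of $A$ is algebraic. An abeloid variety is also algebraic if it admits a homomorphism with finite kernel to an abelian variety.

For a geometrically irreducible subvariety $W\subset A$, put $B_W=\Stab(W)^0$. Let $\langle W\rangle$ be the smallest abeloid subvariety having a translate which contains $W$. Then $B_W\subset\langle W\rangle$.

\subsection{Algebraicity and invariance}
The next lemma is the analogue of a theorem of Ueno on complex tori \cite[\S10]{Uen75}. As in that case, the proof uses a Gauss map.

\begin{lemma}\label{lem:ueno}
Let $F$ be $C$ or a finite extension of $\Q_p$. Let $W$ be a geometrically irreducible subvariety of an abeloid variety $A$ over $F$, with finite stabilizer. Then, after a finite extension of $F$, the group $\langle W\rangle$ is an abelian variety.
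\end{lemma}

\begin{proof}
We allow finite extensions of $F$ throughout. Let $Q\subset W$ be a closed irreducible curve. Its normalization $\widetilde Q$ is projective. Up to a translation, $\widetilde Q\to A$ factors through the homomorphism $\mathrm{Jac}(\widetilde Q)\to A$ dual to $A^\vee\to\Pic^0(\widetilde Q)$. So $\langle Q\rangle$ is an abelian variety. The sum $A'$ of all the $\langle Q\rangle$ is a finite sum, hence an abelian variety contained in $\langle W\rangle$. The map $\pi:W\to A/A'$ contracts every closed irreducible curve, and it suffices to show that $\pi$ is constant.

Put $J_r=\cO_{A,0}/\mathfrak m^{r+1}$. For $w\in W_\reg$, let $\gamma_r(w)$ be the quotient of $J_r$ defined by the translate $W-w$. These quotients are the fibers of the sheaf of principal parts of order $r$ of $W$, which is a coherent quotient of $J_r\otimes\cO_W$ and is locally free on $W_\reg$. Hence $\gamma_r$ is a morphism from $W_\reg$ to a Grassmannian. It extends to a proper modification $W_r\to W$ which is an isomorphism over $W_\reg$.

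Fix $w_0\in W_\reg$ and an affinoid neighborhood $U_0\subset W_\reg$ of it. The closed subsets $U_0\cap\gamma_r^{-1}(\gamma_r(w_0))$ decrease with $r$, so they stabilize. If $w$ lies in all of them, then $W-w$ and $W-w_0$ have the same formal germ at $0$. They are then equal, so $w-w_0\in\Stab(W)$. Thus for large $r$ the map $\gamma_r$ is quasi-finite near $w_0$. As the characteristic is zero, it is unramified on a dense Zariski open subset of $W_\reg$.

Suppose that $\pi$ is not constant. Choose a point $w$ in this open subset and $v\in T_wW$ with $d\pi(v)\ne0$. Embed the Grassmannian in a projective space. Choose $\dim W-1$ hyperplanes through $\gamma_r(w)$ whose differentials cut out the line spanned by $v$ in $T_wW$. Near $w$, their common preimage in $W_r$ is a smooth curve tangent to $v$. Its irreducible component through $w$ maps onto a closed curve in $W$ which $\pi$ does not contract. This is a contradiction.
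\end{proof}

\begin{proposition}\label{prop:dichotomy}
Let $Z$ be a subvariety of an abeloid variety $A$ over $C$, and let $D_1,\dots,D_s\subset Z$ be subvarieties of codimension one. If $\langle Z\rangle$ is not algebraic, then some nonzero abeloid subvariety of $A$ stabilizes $Z$ and every $D_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ueno} applied to $W/B_W$, the quotient $\langle W\rangle/B_W$ is algebraic for every subvariety $W$. We claim that $\langle Z\rangle/(B_Z\cap B_D)$ is algebraic for each $D=D_i$.

This is clear if $B_Z\subset B_D$. Otherwise $D+B_Z=Z$, and hence $B_D\subset B_Z$. Dividing by $B_D$, we may assume that $B_D=0$. Then $\langle D\rangle$ is algebraic and $\langle Z\rangle=\langle D\rangle+B_Z$. Put $H=(\langle D\rangle\cap B_Z)^0$. If $H=B_Z$, then $\langle Z\rangle=\langle D\rangle$ and we are done. Assume that $H\ne B_Z$. For $x\in D$, a component through $x$ of the fiber of $D\to Z/B_Z$ has dimension at least $\dim B_Z-1$, and it lies in $x+H$. So $\dim H=\dim B_Z-1$ and this component equals $x+H$. Thus $H$ stabilizes $D$, which forces $H=0$. Then $B_Z$ is an elliptic curve, and $\langle Z\rangle$ is algebraic. This proves the claim.

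The homomorphism
\[
\langle Z\rangle\longrightarrow\langle Z\rangle/B_Z\times\prod_i\langle Z\rangle/(B_Z\cap B_{D_i})
\]
has algebraic target and non-algebraic source, so its kernel is infinite. The identity component of the kernel has the required property.
\end{proof}

\section{Constructible sheaves on abeloid varieties}\label{sec:sheaves}
In this section, all spaces are over $C$, and $A$ is an abeloid variety. We first prove a vanishing theorem for sheaves, and then deduce Theorem \ref{thm:B}.

\subsection{Review of Zariski-constructible sheaves}
Let $E\subset\ov\Q_p$ be a finite extension of $\Q_p$, which we enlarge whenever needed. For a proper rigid space $Y$, let $D(Y)=D^b_{zc}(Y,\cO_E)[1/p]$ be the category of bounded Zariski-constructible complexes. The following results are stated in the references for $\Z/p^m$ or $\Z_p$. They extend to $\cO_E$ by passing to the limit and restricting scalars.
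\begin{enumerate}
\item[(a)] Zariski-constructibility is preserved by pullbacks and proper direct images, and proper base change holds \cite[Theorems 3.10 and 3.15]{BH22}.
\item[(b)] The category $D(Y)$ has a bounded perverse $t$-structure whose heart is stable under Verdier duality. A perverse sheaf $\cP$ satisfies $\dim\operatorname{supp}\mathcal H^{-d}\cP\le d$ for all $d$ \cite[\S4]{BH22}.
\item[(c)] Proper direct images commute with Verdier duality. Higher direct images of local systems under smooth proper maps are local systems \cite[\S1]{LRZ24}.
\item[(d)] The \'etale cohomological dimension of $Y$ is at most $2\dim Y$ \cite[\S2.8]{Hub96}.
\item[(e)] A finite \'etale cover of a dense Zariski open subset of a normal rigid space extends uniquely to a finite normal cover \cite[Theorem 1.6]{Han20}.
\end{enumerate}
By (e) and Zariski--Nagata purity, a local system with a lattice on a smooth space extends across closed subsets of codimension at least two. By (e) and GAGA, such a local system on a Zariski open subset of a projective variety is algebraic.

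\subsection{Jump loci}
A continuous character $\chi:T_pA\to C^\times$ has values in the principal units. It defines a homomorphism $\Lambda:=\cO_E[[T_pA]]\to\cO_C$. It also defines locally constant \'etale sheaves $(\cO_C/p^m)(\chi)$ on $A$. The following construction is the usual Mellin transform, cf.\ \cite{BSS18,EK21}.

\begin{lemma}\label{lem:mellin}
For $\cG\in D^b_{zc}(A,\cO_E)$ there is a perfect complex $M(\cG)$ of $\Lambda$-modules such that, for every continuous $\chi:T_pA\to C^\times$,
\[
M(\cG)\otimes^L_{\Lambda,\chi}\cO_C\cong R\varprojlim_mR\Gamma\bigl(A,\cG\otimes^L(\cO_C/p^m)(\chi)\bigr).
\]
\end{lemma}

\begin{proof}
For an open ideal $I\subset\Lambda$, view $\Lambda/I$ as a local system by the tautological character, and put $M_I=R\Gamma(A,\cG\otimes^L\Lambda/I)$. By (d) and the projection formula, $M_I\otimes^L_{\Lambda/I}N=R\Gamma(A,\cG\otimes^LN)$ for every $\Lambda/I$-module $N$. When $N$ is the residue field, this complex has finite total dimension by (a). So the $M_I$ form a compatible system of perfect complexes, and their limit $M(\cG)$ is perfect over $\Lambda$. Each map $\Lambda\to\cO_C/p^m$ factors through some $\Lambda/I$, which gives the formula.
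\end{proof}

We put $H^k(A,\cG\otimes\chi)=H^k(M(\cG)\otimes^L_{\Lambda,\chi}C)$. For $\chi\in\Ch(A)$, this is the cohomology of the object $\cG\otimes\chi$ of $D(A)$, with scalars extended to $C$.

\begin{definition}
For $\cG\in D(A)$, put
\[
S^k_r(\cG)=\{\chi\in\Ch(A):\dim H^k(A,\cG\otimes\chi)\ge r\},\qquad S^k(\cG)=S^k_1(\cG).
\]
For an abeloid subvariety $B\subset A$ and $\psi\in\Ch(B)$, the set $\{\chi:\chi|_{T_pB}=\psi\}$ is called \emph{linear of corank $\dim B$}. A subset of $\Ch(A)$ \emph{has corank at least $i$} if it is contained in a finite union of linear subsets, each of corank at least $i$.
\end{definition}

Since $T_p(A/B)$ is free, the linear subsets attached to $B$ are the cosets $\chi_0\Ch(A/B)$. Every subset has corank at least $i$ when $i\le0$.

Jump loci and linear subsets are the $\ov\Q_p$-points of closed subschemes of $\operatorname{Spec}\Lambda[1/p]$. This scheme is Jacobson, and its closed points have residue fields finite over $\Q_p$. Hence \emph{any inclusion or equality between finite unions of such sets remains valid for $C$-valued characters}.

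\begin{lemma}\label{lem:character}
Let $\V$ be an $E$-local system with a lattice on an abeloid variety $B$. Then $H^*(B,\V\otimes\psi)=0$ for all but finitely many $\psi\in\Ch(B)$.
\end{lemma}

\begin{proof}
Since $\pi_1(B)$ is abelian, $\V$ is a successive extension of characters after enlarging $E$. So it suffices to show that a nontrivial character $\rho$ of $\pi_1(B)$ has no cohomology. We use Mumford's argument for line bundles \cite[\S8]{Mum74}. We have $H^0(B,\rho)=0$. Let $k\ge1$ and assume that $H^j(B,\rho)=0$ for $j<k$. For the addition map $\mu$ we have $\mu^*\rho=\rho\boxtimes\rho$. By base change and the Leray spectral sequence of a projection, $H^k(B\times B,\mu^*\rho)=0$. The identity of $H^k(B,\rho)$ factors through this group, by restriction to $B\times\{0\}$.
\end{proof}

\subsection{The vanishing theorems}

\begin{theorem}\label{thm:sheaf}
Let $\cF\in D(A)$ be a sheaf with $\dim\operatorname{supp}\cF\le d$. Then $S^{d+i}(\cF)$ has corank at least $i$.
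\end{theorem}

\begin{proof}
We use induction on $\dim A$, and then on $d$. Suppose that $0\to\cF_1\to\cF\to\cF_2\to0$ is exact and $\dim\operatorname{supp}\cF_2<d$. By induction, $S^{d+i-1}(\cF_2)$ and $S^{d+i}(\cF_2)$ have corank at least $i$. So the assertions for $\cF$ and for $\cF_1$ are equivalent. We may therefore assume that $\cF=j_!\V$, where $\V$ is a local system on a smooth dense Zariski open subset $U$ of a $d$-dimensional subvariety $Z$, and $j:U\to A$ is the inclusion.

For the same reason we may enlarge $U$, as long as $\V$ extends. By purity, we may thus assume that $U=Z_\reg\setminus(D_1\cup\dots\cup D_s)$, where the $D_i$ have codimension one in $Z$.

First assume that $A'=\langle Z\rangle$ is algebraic. After a translation we have $Z\subset A'$. The preimage of a linear subset under $\Ch(A)\to\Ch(A')$ is linear of the same corank, so we may take $A=A'$. Then $\cF$ is algebraic, and its twisted cohomology can be computed algebraically \cite[Theorem 3.7.2]{Hub96}. Choose isomorphisms $C\cong\mathbb C$ and $\ov\Q_p\cong\mathbb C$. By Artin's comparison theorem, we may work with constructible sheaves on a complex abelian variety.

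Schnell's theorem \cite[\S7]{Schn15} states that, for a perverse sheaf $\cP$, the set of $\rho:H_1(A,\Z)\to\mathbb C^\times$ with $H^i(A,\cP\otimes\rho)\ne0$ is a finite union of cosets $\{\rho:\rho|_{H_1(B,\Z)}=\rho_0\}$, where $B$ is an abelian subvariety of dimension at least $|i|$. The intersection of such a coset with $\Ch(A)$ is empty or linear of corank $\dim B$. Since $\cF[d]$ lies in perverse degrees $\le0$, the assertion follows from the perverse spectral sequence.

Now assume that $\langle Z\rangle$ is not algebraic. By Proposition \ref{prop:dichotomy}, some abeloid subvariety $B$ of dimension $b>0$ stabilizes $Z$ and $U$. Let $q:A\to A/B$ be the quotient map. Then $U'=q(U)$ is connected of dimension $d-b$, and $U=q^{-1}(U')$. By (a) and (c), each $R^cq_*(\cF\otimes\chi)$ is the extension by zero of a local system on $U'$. Apply Lemma \ref{lem:character} to one fiber of $U\to U'$. We obtain a finite set $\Psi\subset\Ch(B)$ such that $Rq_*(\cF\otimes\chi)=0$ unless $\chi|_{T_pB}\in\Psi$.

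It remains to consider finitely many cosets $\chi_0\Ch(A/B)$. Suppose that $\chi_0\cdot q^*\eta\in S^{d+i}(\cF)$. By the Leray spectral sequence and (d), we have
\[
\eta\in S^{d+i-c}\bigl(R^cq_*(\cF\otimes\chi_0)\bigr)\quad\text{for some }0\le c\le2b.
\]
These sheaves are supported in dimension $d-b$, and $d+i-c\ge(d-b)+(i-b)$. By induction on $\dim A$, the set of such $\eta$ has corank at least $i-b$ in $\Ch(A/B)$. The map $\eta\mapsto\chi_0\cdot q^*\eta$ sends linear subsets to linear subsets and raises the corank by $b$. This finishes the proof.
\end{proof}

\begin{theorem}\label{thm:complex}
\begin{enumerate}
\item If $\cP\in D(A)$ is perverse, then $S^i(\cP)$ has corank at least $|i|$.
\item For every $\cG\in D(A)$, the set $S^k_r(\cG)$ is a finite union of linear subsets.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $S^i(\cP)\subset\bigcup_dS^{d+i}(\mathcal H^{-d}\cP)$. So for $i\ge0$ the assertion follows from (b) and Theorem \ref{thm:sheaf}. For $i<0$, use that $H^i(A,\cP\otimes\chi)$ is dual to $H^{-i}(A,\mathbb D\cP\otimes\chi^{-1})$ by (c).

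(2) We use induction on $\dim A$; a similar induction appears in \cite{Yun26} for mixed Hodge modules. By (1), there is a finite union $S$ of linear subsets of positive corank which contains $S^i({}^p\mathcal H^l\cG)$ for all $l$ and all $i\ne0$. For $\chi\notin S$, the perverse spectral sequence degenerates. Hence $\dim H^k(A,\cG\otimes\chi)$ is the Euler characteristic of ${}^p\mathcal H^k\cG\otimes\chi$. By Lemma \ref{lem:mellin}, this number $h$ does not depend on $\chi$.

If $r\le h$, then the closed set $S^k_r(\cG)$ contains the complement of $S$. As $\Lambda$ is a domain, it equals $\Ch(A)$. If $r>h$, then $S^k_r(\cG)\subset S$. Let $\chi_0\Ch(A/B)$ be one of the cosets which make up $S$, and let $q:A\to A/B$ be the quotient map. The intersection of $S^k_r(\cG)$ with this coset is $\chi_0\cdot q^*S^k_r(Rq_*(\cG\otimes\chi_0))$, to which the induction hypothesis applies.
\end{proof}

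A linear subset is irreducible of codimension twice its corank. So Theorem \ref{thm:complex} gives both parts of Theorem \ref{thm:B}.

\section{Line bundles, characters and Hodge--Tate weights}\label{sec:HT}
In this section, $A$ is an abeloid variety over $K$. We express the coherent cohomology of line bundles in terms of the \'etale cohomology of characters.

\subsection{Topologically $p$-torsion line bundles}
Let $A^\vee\tp\subset A^\vee$ be the open subgroup of line bundles $L$ such that $L^{p^m}$ tends to $\cO_A$ \cite{Far19}. Let $\nu$ be the projection from the pro-\'etale site to the \'etale site, and write $\nu^*$ for the pullback to $\widehat\cO$-modules. We use two known results.

\begin{proposition}\label{prop:heuer}
\begin{enumerate}
\item For every $L\in A^\vee(C)$ there is an integer $m$ prime to $p$ with $L^m\in A^\vee\tp(C)$.
\item Let $B$ be an abeloid variety over $C$. For $L\in B^\vee\tp(C)$ there is a unique continuous character $\chi_L:T_pB\to C^\times$ with $\nu^*L\cong\chi_L\otimes\widehat\cO$. The map $L\mapsto\chi_L$ is an injective homomorphism, compatible with pullback along homomorphisms of abeloid varieties.
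\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from the Fontaine decomposition of $A^\vee(C)$ as the direct sum of $A^\vee\tp(C)$ and the prime-to-$p$ torsion \cite[Theorem 1.4(1)]{NSZ26}. This is where we need $K$ to be finite over $\Q_p$.

By \cite[Theorems 1.2 and 1.8]{Heu24}, topologically torsion line bundles embed continuously in the character group of $\pi_1(B)$, and the character of $L$ is the unique one which induces $\nu^*L$. In our case $\chi_L^{p^m}\to1$, so $\chi_L$ factors through $T_pB$. Compatibility with pullback follows from uniqueness.
\end{proof}

Let $L\in A^\vee\tp(K)$, and trivialize its fiber at the origin. Since $H^0(A_{C,\text{pro\'et}},\widehat\cO)=C$, there is exactly one isomorphism $\nu^*L\cong\chi_L\otimes\widehat\cO$ compatible with the trivializations at the origin. By uniqueness, both $\chi_L$ and this isomorphism are $\Gamma_K$-equivariant. So the sheaves $(\cO_C/p^m)(\chi_L)$ carry semilinear actions of $\Gamma_K$.

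Let $g:Y\to A$ be a morphism from a proper rigid space over $K$, and let $j:U\to Y$ be a Zariski open immersion. Put
\[
H^k(Y,\chi_L)=H^k(A_C,Rg_*\Z_p\otimes\chi_L),\qquad
H^k_c(U,\chi_L)=H^k(A_C,Rg_*j_!\Z_p\otimes\chi_L).
\]
By Lemma \ref{lem:mellin}, these are finite dimensional $C$-vector spaces with functorial semilinear $\Gamma_K$-actions. Recall that the representations $C(a)$, $a\in\Z$, are pairwise non-isomorphic \cite{Tat67}.

\subsection{Hodge--Tate weights}

\begin{proposition}\label{prop:HT}
Assume that $Y$ is smooth and proper, and let $L\in A^\vee\tp(K)$. Then $H^k(Y,\chi_L)$ has a $\Gamma_K$-stable filtration with graded pieces
\[
H^b(Y,\Omega_Y^a\otimes L)\otimes_KC(-a),\qquad a+b=k.
\]
\end{proposition}

\begin{proof}
Choose a nonunit $\varpi\in\cO_C$ dividing $p$ such that $\chi_L\equiv1\bmod\varpi$. Filter the map of \'etale sheaves
\[
(\cO_C/\varpi^m)(\chi_L)\longrightarrow(\cO^+_{Y_C}/\varpi^m)(\chi_L)
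\]
by the powers of $\varpi$. Each graded piece is the map $\cO_C/\varpi\to\cO^+_{Y_C}/\varpi$, which induces an almost isomorphism on cohomology by the primitive comparison theorem \cite[Theorem 5.1]{Sch13}. Passing to the limit and inverting $p$, we get equivariant isomorphisms
\[
H^k(Y,\chi_L)\cong H^k(Y_{C,\text{pro\'et}},\chi_L\otimes\widehat\cO)\cong H^k(Y_{C,\text{pro\'et}},\nu^*L).
\]
We have $R^a\nu_*\widehat\cO=\Omega^a_{Y_C}(-a)$ by \cite[Proposition 3.23]{Sch13b}. So the Leray spectral sequence for $\nu$ has $E_2$-terms $H^b(Y,\Omega^a_Y\otimes L)\otimes_KC(-a)$. Its differentials are equivariant and change $a$, hence they vanish.
\end{proof}

\begin{proposition}\label{prop:top}
Assume that $Y$ is smooth and proper of pure dimension $n$, and let $L\in A^\vee\tp(K)$. Let $D\subset Y$ be closed with $\dim D<n$. If $H^i(Y,\omega_Y\otimes L)\ne0$, then $H^{n+i}_c(Y\setminus D,\chi_L)\ne0$.
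\end{proposition}

\begin{proof}
Let $Z$ be a reduced proper rigid space over $A$. We claim that every Jordan--H\"older factor of $H^*(Z,\chi_L)$ is of the form $C(-a)$ with $a\le\dim Z$. Take a resolution $Z'\to Z$. It is an isomorphism outside a nowhere dense closed subset $Z_0$, whose preimage $Z_0'$ is also nowhere dense. Proper base change gives an equivariant exact sequence
\[
H^{k-1}(Z_0',\chi_L)\to H^k(Z,\chi_L)\to H^k(Z',\chi_L)\oplus H^k(Z_0,\chi_L).
\]
The claim follows from Proposition \ref{prop:HT} by induction on $\dim Z$.

Now consider the equivariant exact sequence
\[
H^{n+i}_c(Y\setminus D,\chi_L)\to H^{n+i}(Y,\chi_L)\to H^{n+i}(D,\chi_L).
\]
The factor $C(-n)$ occurs in the middle term by Proposition \ref{prop:HT}. By the claim, it does not occur in the right term. So it occurs in the left term.
\end{proof}

\section{Generic vanishing}\label{sec:GV}
In this section, we prove Theorem \ref{thm:A}. We keep the notation $f:X\to A$, $n$ and $d$ of the introduction.

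\subsection{Reduction to characters}
Fix an irreducible component $V$ of $V^{a,b}_r$, with $r\ge1$. After enlarging $K$, it is defined over $K$ and has a $K$-point $L_0$. By Proposition \ref{prop:heuer}(1), choose $m$ prime to $p$ with $L_0^m\in A^\vee\tp$, and put
\[
\cU=\{L\in A^\vee(\ov K):L^m\in A^\vee\tp\}.
\]
Then $V\cap\cU$ is the set of $\ov K$-points of a nonempty open subspace of $V$. It is therefore Zariski dense in $V$.

Let $f':X'\to A$ be the base change of $f$ along $[m]:A\to A$. The map $X'\to X$ is finite \'etale. For $L\in A^\vee(C)$ we have $[m]^*L=L^m$, and $[m]_*\cO_{A_C}=\bigoplus_{\tau\in A^\vee[m]}\tau$. Hence, for all $a'$ and $b'$,
\begin{equation}\label{eq:cover}
\dim H^{b'}(X'_C,\Omega^{a'}\otimes f'^*L^m)=\sum_{\tau\in A^\vee[m]}h^{a',b'}(L\otimes\tau).
\end{equation}
Every $L\in\cU$ is defined over a finite extension of $K$. So the results of section \ref{sec:HT} apply to $f'$ and $L^m$.

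\begin{lemma}\label{lem:transport}
Let $B\subset A_C$ be an abeloid subvariety and $\psi\in\Ch(B)$. There is a finite union $\Theta\subset A^\vee_C$ of translates of an abeloid subvariety of codimension $\dim B$ such that
\[
\{L\in\cU:\chi_{L^m}|_{T_pB}=\psi\}=\Theta\cap\cU.
\]
\end{lemma}

\begin{proof}
We may assume that the left side contains some $L_1$. By Proposition \ref{prop:heuer}(2), it then consists of the $L\in\cU$ with $L^m|_B\cong L_1^m|_B$. So we can take for $\Theta$ a fiber of the surjective homomorphism $A_C^\vee\to B^\vee$, $L\mapsto L^m|_B$.
\end{proof}

By the density of $V\cap\cU$, we obtain the following criterion:
\begin{equation}\label{eq:criterion}
\parbox{0.8\textwidth}{if $\chi_{L^m}$ lies in a fixed finite union of linear subsets of corank at least $e$ for all $L\in V\cap\cU$, then $\codim V\ge e$.}
\end{equation}
Here, and below, linear subsets and jump loci include their $C$-valued characters.

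\subsection{Codimension bounds}

\begin{theorem}\label{thm:codim}
\begin{enumerate}
\item We have $\codim V^{n,i}\ge i-(n-d)$ and $\codim V^{0,i}\ge d-i$.
\item We have $\codim V^{a,b}\ge|a+b-n|-\delta(f)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Serre duality, $L\mapsto L^{-1}$ exchanges $V^{a,b}$ and $V^{n-a,n-b}$. So it suffices to prove the first inequality in (1), and to prove (2) when $a+b\ge n$.

(1) Let $V$ be a component of $V^{n,i}$. Let $D\subset X'$ be the union of the fibers of $f'$ of dimension greater than $n-d$. It is the preimage of $f^{-1}(A_{n-d+1})$, a proper closed subset of $X$, so $\dim D<n$. Let $j:X'\setminus D\to X'$ be the inclusion, and put $\cG=Rf'_*j_!\Q_p\in D(A_C)$. By proper base change and (d), the sheaves $\mathcal H^c\cG$ vanish for $c>2(n-d)$. They are supported on $f'(X')$, which has dimension $d$. For $c\le2(n-d)$ we have
\[
n+i-c\ge d+\bigl(i-(n-d)\bigr).
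\]
By Theorem \ref{thm:sheaf}, the set $S^{n+i}(\cG)\subset\bigcup_cS^{n+i-c}(\mathcal H^c\cG)$ has corank at least $i-(n-d)$.

For $L\in V\cap\cU$ we have $H^i(X'_C,\omega\otimes f'^*L^m)\ne0$ by \eqref{eq:cover}. Proposition \ref{prop:top} then gives $\chi_{L^m}\in S^{n+i}(\cG)$, and we conclude by \eqref{eq:criterion}.

(2) Let $V$ be a component of $V^{a,b}$, and put $k=a+b$ and $\cG=Rf'_*\Q_p$. The sheaf $\mathcal H^c\cG$ is supported on $[m]^{-1}A_l$ with $l=\lceil c/2\rceil$. So its support has dimension at most $n+\delta(f)-c$. By Theorem \ref{thm:sheaf}, the set $S^k(\cG)$ has corank at least $k-n-\delta(f)$. For $L\in V\cap\cU$ we have $\chi_{L^m}\in S^k(\cG)$, by \eqref{eq:cover} and Proposition \ref{prop:HT}. We conclude again by \eqref{eq:criterion}.
\end{proof}

\subsection{Linearity}
To separate the individual Hodge numbers from their sum, we use the semicontinuity argument of Arapura and Simpson \cite{Ara92,Sim93}.

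\begin{theorem}\label{thm:linear}
Every irreducible component $V$ of $V^{a,b}_r$ is a translate of an abeloid subvariety of $A^\vee_C$.
\end{theorem}

\begin{proof}
Put $k=a+b$, and define a function on $A^\vee(C)$ by
\[
\varphi(L)=\sum_{a'+b'=k}\ \sum_{\tau\in A^\vee[m]}h^{a',b'}(L\otimes\tau).
\]
Each summand is upper semicontinuous for the Zariski topology. Let $s$ be the generic value of $\varphi$ on $V$. For $L\in\cU$ we have $\varphi(L)=\dim H^k(X',\chi_{L^m})$, by \eqref{eq:cover} and Proposition \ref{prop:HT}. Apply Theorem \ref{thm:complex}(2) to $Rf'_*\Q_p$, and then Lemma \ref{lem:transport}. We obtain a finite union $\Theta$ of translates of abeloid subvarieties such that
\[
\{\varphi\ge s\}\cap\cU=\Theta\cap\cU.
\]
Since $V\cap\cU$ is dense in $V$, one of these translates contains $V$. Write it as $\Theta_0=L_0\otimes H$, where $H$ is an abeloid subvariety.

The subgroup $H[p^\infty]$ is Zariski dense in $H$. Indeed, the identity component of its closure has a $p$-adic Tate module of rank $2\dim H$. Torsion points are defined over $\ov K$, so $L_0\otimes H[p^\infty]\subset\Theta\cap\cU$. It follows that $\varphi\ge s$ on all of $\Theta_0$.

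The generic value of each summand of $\varphi$ on $\Theta_0$ is at most its generic value on $V$. The former values add up to at least $s$, and the latter add up to $s$. So they agree for every summand. In particular $h^{a,b}\ge r$ on $\Theta_0$. As $V$ is a component of $V^{a,b}_r$, we get $V=\Theta_0$.
\end{proof}

\begin{example}\label{ex:torsion}
Let $J$ be an elliptic curve over $K$, and let $\phi$ be the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $J^2$. Choose $q\in K$ with $0<|q|<1$. Let $X$ be the quotient of $J^2\times\mathbb G_m$ by $(x,z)\mapsto(\phi x,qz)$. The projection $f$ to the Tate curve $A=\mathbb G_m/q^{\Z}$ is smooth and proper.

The eigenvalues of $\phi$ on $H^1(J^2,\cO)$ are $\lambda^{\pm1}$, where $\lambda=(3+\sqrt5)/2$. Over $C$ we therefore have $R^1f_*\cO_X=L_\lambda\oplus L_\lambda^{-1}$, where $L_\lambda$ is the line bundle with constant factor of automorphy $\lambda$. By the Leray spectral sequence,
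\[
V^{0,1}=\{\cO_A,\ L_\lambda,\ L_\lambda^{-1}\}.
\]
Since $|\lambda|=1$ and $\lambda$ is not a root of unity, $L_\lambda$ has infinite order in $A^\vee(C)=C^\times/q^{\Z}$. So $V^{0,1}$ has isolated points which are not torsion.
\end{example}

\section{Varieties of Kodaira dimension zero}\label{sec:kod}
In this section, we deduce Theorem \ref{thm:C} from Theorem \ref{thm:linear}. We follow the method of Ein--Lazarsfeld \cite{EL97}, in the form presented in \cite{Par12}.

\subsection{A vanishing theorem}
We need a case of Koll\'ar's vanishing theorem \cite{Kol86} in which the source is not algebraic. The proof is that of Esnault--Viehweg \cite{EV92}, with $p$-adic Hodge theory supplying the degeneration.

\begin{lemma}\label{lem:kollar}
Let $X$ be smooth and proper of pure dimension $n$ over $K$. Let $g:X\to Y$ be a morphism to a projective variety, and let $H$ be very ample on $Y$. Then $H^i(Y,g_*\omega_X\otimes H)=0$ for $i>0$.
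\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. For $N\ge1$, the preimage in $X$ of a general member of $|H^N|$ is a smooth divisor, possibly empty. This follows from generic smoothness \cite[Theorem 1.1]{BH22}, applied to the universal member.

Let $D$ be such a divisor for $N=1$. The Hodge--de Rham spectral sequence of $\Omega_X^\bullet(\log D)$ degenerates \cite{LP19,DLLZ23}. So $H^1(X,\omega_X(D))$ injects into $H^{n+1}(X,\Omega^\bullet_X(\log D))$. For $N\ge1$, the inclusion
\[
\Omega_X^\bullet(\log D)\longrightarrow\Omega_X^\bullet(\log D)((N-1)D)
\]
is a quasi-isomorphism, because the residues on the successive quotients are nonzero integers. Hence $H^1(X,\omega_X(D))\to H^1(X,\omega_X(ND))$ is injective. The group $H^1(Y,g_*\omega_X\otimes H)$ injects into its source, and the composite factors through $H^1(Y,g_*\omega_X\otimes H^N)$. The latter is zero for large $N$. This proves the case $i=1$.

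Now take $N$ so large that $g_*\omega_X\otimes H^{N+1}$ has no higher cohomology. Choose a general member of $|H^N|$, with smooth preimage $D'$, which contains no associated point of $R^1g_*\omega_X$. Adjunction gives an exact sequence
\[
0\to g_*\omega_X\otimes H\to g_*\omega_X\otimes H^{N+1}\to g_*\omega_{D'}\otimes H\to0.
\]
The case $i\ge2$ follows from the induction hypothesis for $D'$.
\end{proof}

\subsection{The image in an abeloid variety}

\begin{theorem}\label{thm:kawamata}
Assume that $P_1(X)=P_2(X)=1$, or that $X$ has Kodaira dimension zero. Then $f(X_C)$ is a translate of an abeloid subvariety of $A_C$.
\end{theorem}

\begin{proof}
We enlarge $K$ whenever needed. First assume that $P_1(X)=P_2(X)=1$. Let $B$ be the identity component of the stabilizer of $f(X)$. Then $W=f(X)/B$ has finite stabilizer in $A/B$, and we must show that $W$ is a point. By Lemma \ref{lem:ueno}, $A'=\langle W\rangle$ is an abelian variety. After a translation we get a morphism $g:X\to A'$ with image $W$. Put $\cF=g_*\omega_X$.

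Let $H$ be a very ample line bundle on $A'^\vee$, with associated isogeny $\phi_H:A'^\vee\to A'$. The sheaf $\phi_H^*\cF$ is the direct image of the canonical bundle of a finite \'etale cover of $X$. So $H^i(A'^\vee,\phi_H^*\cF\otimes H)=0$ for $i>0$, by Lemma \ref{lem:kollar}. By Hacon's criterion \cite[Theorem 1.2]{Hac04}, this vanishing for all sufficiently ample $H$ implies that $\cF$ is a GV-sheaf. For a GV-sheaf on $A'$, an isolated point of
\[
V^0(\cF)=\{L:H^0(A',\cF\otimes L)\ne0\}
\]
satisfies $H^{\dim A'}(A',\cF\otimes L)\ne0$; see \cite[Lemma 1.8]{Par12}.

We claim that the origin is an isolated point of $V^0(\cF)$. This set is the locus $V^{n,0}$ for $g$, and it contains the origin since $P_1(X)=1$. By Theorem \ref{thm:linear}, a component $\Theta$ through the origin is an abelian subvariety of $A'^\vee_C$. For $L\in\Theta(C)$, choose nonzero sections of $\omega_{X_C}\otimes g^*L$ and $\omega_{X_C}\otimes g^*L^{-1}$. Since $P_2(X)=1$, the sum of their divisors is the unique effective bicanonical divisor. This divisor has only finitely many decompositions, so $g^*L$ takes finitely many values. As $\Theta(C)$ is divisible, $g^*L$ is trivial for all $L\in\Theta(C)$.

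Let $X_C\to W_1\to W_C$ be the Stein factorization. Then $W_1$ is projective and irreducible. By the projection formula, every $L\in\Theta(C)$ is trivial on $W_1$. For a smooth projective curve $Q$ mapping to $W_1$, the map $\Theta\to\Pic^0(Q)$ is therefore zero. So is its dual $\mathrm{Jac}(Q)\to A'_C\to\Theta^\vee$. Thus $W_1\to\Theta^\vee$ contracts all curves, and is constant. Since $W$ generates $A'$ and $A'_C\to\Theta^\vee$ is surjective, we get $\Theta=0$. This proves the claim.

It follows that $H^{\dim A'}(A',\cF)\ne0$. As $\cF$ is supported on $W$, we have $W=A'$. But $W$ has finite stabilizer, so it is a point.

Now assume that $X$ has Kodaira dimension zero. We reduce to the first case by the usual covering trick. Choose $0\ne s\in H^0(X,\omega_X^m)$. Take a geometrically irreducible component of the cover $\{t^m=s\}$ in the total space of $\omega_X$, and resolve it without changing its smooth locus. We get a surjection $\pi:\widetilde X\to X$ which is finite \'etale over $\{s\ne0\}$, together with a nonzero section $t$ of $\pi^*\omega_X$. We have $\omega_{\widetilde X}=\pi^*\omega_X(R)$, where $R$ is effective and supported on $\{t=0\}$. Hence $P_1(\widetilde X)\ge1$, and $\omega_{\widetilde X}^2$ embeds in $\pi^*\omega_X^N$ for some multiple $N$ of $m$.

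Let $u$ be a section of $\pi^*\omega_X^N$. The characteristic polynomial over $X$ of the meromorphic function $u/t^N$ has coefficients $c_j/s^{jN/m}$, with $c_j\in H^0(X,\omega_X^{jN})$. These coefficients are constant, because $P_{jN}(X)=1$. So $u/t^N$ is constant, and therefore $P_1(\widetilde X)=P_2(\widetilde X)=1$. Since $f\circ\pi$ and $f$ have the same image, the first case applies.
\end{proof}

The image of the Albanese map generates the Albanese variety, so Theorem \ref{thm:C} follows.

\end{document}
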